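\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\stp}{stp}
\DeclareMathOperator{\dcl}{dcl}
\newcommand{\ZZ}{\mathbb{Z}_2}
\newcommand{\QQ}{\mathbb{Q}_2}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

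\title[Groups with large symmetric sections]{The Cherlin--Zilber conjecture holds for groups with large symmetric sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an infinite simple group of Morley rank $r$ is algebraic if it has $\Sym(t)$ as a definable section for some $t\geqslant 104\log_2r+144$. No inductive hypothesis is made. Consequently, a connected definably primitive group of finite Morley rank which is generically $t$-transitive on a set of rank $n$, where $t\geqslant 3000+500\log_2n$, either has affine type or is $PGL_N(F)$ acting on a Grassmannian.
\end{abstract}

\maketitle

\section{Introduction}

This paper gives a criterion for a simple group of finite Morley rank to be algebraic. Let $G$ be an infinite simple group of Morley rank $r$. If a definable subgroup of $G$ maps definably onto the symmetric group $\Sym(t)$, and $t$ exceeds a fixed multiple of $\log r$, then $G$ is a Chevalley group over an algebraically closed field. For comparison, $PGL_t(F)$ involves $\Sym(t)$ and has dimension only $t^2-1$.

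The \emph{Cherlin--Zilber conjecture} predicts that every infinite simple group of finite Morley rank is algebraic. It is known for groups with an infinite elementary abelian $2$-subgroup \cite{ABC}. For the other groups with involutions, the general results concern minimal counterexamples. Thus Burdges \cite{Bu09} treats Pr\"ufer $2$-rank at least $3$ when all proper simple sections are algebraic, and the identification theorems of Berkman and Borovik \cite{BB04,BB26} also make assumptions on proper subgroups. Such assumptions are hard to check for a group that is given by an action.

Borovik and Cherlin \cite{BC08} bounded the rank of a definably primitive group in terms of the rank of the set, by bounding its degree of generic transitivity. They conjectured the optimal bound.

\begin{conj}[{\cite[Problem 9]{BC08}}]\label{conj:BC}
The only faithful, transitive and generically $(n+2)$-transitive actions of connected groups of finite Morley rank on sets of rank $n\geqslant1$ are those of $PGL_{n+1}(F)$ on $\mathbb P^n(F)$, with $F$ algebraically closed.
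\end{conj}

This is known for $n=2$ \cite{AW}, and primitive groups of affine type give no counterexample \cite{BB4}. Freitag and Moosa \cite{FM} proved it for algebraic actions in characteristic $0$. Karhum\"aki and Ramsey \cite{KR} proved it for algebraic actions in every characteristic, and showed that it follows from the Cherlin--Zilber conjecture. Much more should be true. Popov \cite{Popov} showed that in characteristic $0$ a simple algebraic group not of type $A$ is never generically $5$-transitive, and Berkman and Borovik \cite{BB4} ask for an analogue in finite Morley rank.

We prove, unconditionally, a case of the Cherlin--Zilber conjecture which is strong enough to give such an analogue with a logarithmic threshold.

\begin{customthm}{\ref{th:sym}}
Let $G$ be a connected group of finite Morley rank with an infinite simple definable normal subgroup $L$ such that $C_G(L)=1$. Suppose that $\Sym(t)$ is a definable section of $G$, where $t\geqslant104\log_2\rk G+144$. Then $G=L$, and $G$ is a Chevalley group over an algebraically closed field.
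\end{customthm}

\begin{customthm}{\ref{th:prim}}
Let $G$ be a connected group of finite Morley rank acting faithfully, definably primitively and generically $t$-transitively on a set $X$ of rank $n\geqslant 1$, where $t\geqslant3000+500\log_2n$. Then either $(G,X)$ has affine type, or it is isomorphic to $PGL_N(F)$ acting on a Grassmannian of $F^N$, with $F$ algebraically closed.
\end{customthm}

Conjecture~\ref{conj:BC} for $n\geqslant10^4$ follows at once. We do not obtain a threshold independent of the rank, and we do not classify the groups of affine type.

The proof decomposes $G$ into weights for a large $2$-torus. If some small centraliser has a non-algebraic simple factor, a halving argument produces a subgroup whose weights resemble those of a classical group. Its involutions form a generic projective geometry, and coordinatising this geometry makes the factor linear, hence algebraic.

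Several ingredients are adapted from elsewhere. The rank formula is an analogue of the Brauer--Wielandt formula, and its proof uses Thompson's method of counting pairs of involutions and the covariant map of \cite{BBC}. The coordinatisation is the classical one by perspectivities, combined with Hrushovski's theorem on germs. The last stage follows the nilpotent signalizer functor argument \cite{Bu04} and the Curtis--Tits identification of \cite{BB04}.

\section{Symmetric sections and generically highly transitive actions}

We work in a saturated structure of finite Morley rank and write $\rk$ for the rank. Groups are definable, except for $2$-subgroups, and $d(\cdot)$ denotes the definable hull. Genericity and independence are taken over a small model containing the parameters named so far. A simple group is \emph{algebraic} if it is a Chevalley group over an algebraically closed field; it is then definably so, over a definable field.

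We use the basic theory in \cite{BN,ABC} freely. In particular, a connected solvable group has nilpotent derived subgroup and trivial Weyl group, and a connected definable group of automorphisms of an algebraic simple group is inner. A quasisimple group with algebraic simple quotient is algebraic \cite{AC}.

\begin{defn}
An action of $G$ on a set $X$ of degree $1$ is \emph{generically $t$-transitive} if $G$ has an orbit of full rank on $X^t$. A primitive group has \emph{affine type} if it has a regular abelian normal subgroup. A connected group $B$ is \emph{single-headed} if it has a unique maximal proper definable normal subgroup, and the quotient $\hd(B)$ is simple and non-abelian.
\end{defn}

\subsection*{Proofs: linear groups and Weyl groups}

\begin{fact}[\cite{Po01,Mu,BoBu}]\label{f:lin}
Let $N$ be an infinite simple definable subgroup of $GL_n(F)$, for a definable field $F$. In positive characteristic $N$ is algebraic. In characteristic $0$, if $N$ is not Zariski closed, then it has no involutions, its Borel subgroups are conjugate and lie in algebraic tori, and each non-trivial element has a non-trivial power in a Borel subgroup.
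\end{fact}

\begin{lem}\label{l:dense}
Let $D$ be a connected Zariski dense subgroup of a simple adjoint algebraic group $\mathbf H(F)$, where $F$ is an infinite definable field. If $D$ contains an involution $z$, then $D=\mathbf H(F)$.
\end{lem}

\begin{proof}
A minimal normal subgroup $N$ of $D$ is dense and simple, and $C_D(N)=1$. Suppose that $N$ is algebraic. By \cite{BT} its embedding is a field embedding followed by an isogeny. The field embedding is onto, since $F$ has no proper infinite definable subfield. So $N=\mathbf H(F)$.

Otherwise we argue as in \cite{BoBu}. Let $A$ be a Borel subgroup of $N$. Then $D=NN_D^\circ(A)$, and $N_D^\circ(A)$ centralises $A$ and contains a Sylow $2$-subgroup of $D$. Hence every Borel subgroup of $N$ is centralised by an $N$-conjugate of $z$. Some Borel subgroup contains an element $x\ne1$ inverted by $z$. If $z^n$ centralises $x$, then $zz^n\in N$ inverts $x$. So $N$ has an involution, a contradiction.
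\end{proof}

A module is \emph{irreducible} if it has no proper non-zero definable submodule. Let $D$ be connected, $B\unlhd D$ connected, and $\Gamma=[\Gamma,B]\neq0$ a $D$-module. Then $\Gamma$ has an irreducible quotient: factor out a maximal proper connected submodule, and then the fixed points of $B$. The next lemma uses a form of Zilber's field theorem (compare \cite{De}).

\begin{lem}\label{l:schur}
In this situation let $M$ be an irreducible quotient of $\Gamma$. Suppose that $B$ is single-headed, and that a $2$-torus of $D$ acts non-trivially on $\hd(B)$. If there is an infinite definable family of $D$-homomorphisms $\Gamma\to M$, then $\hd(B)$ is algebraic.
\end{lem}

\begin{proof}
Modulo the common kernel of the family, $\Gamma$ is a finite power of $M$. So the division ring $F$ of definable $D$-endomorphisms of $M$ contains an infinite definable family. Evaluation at a non-zero vector embeds $F$ in $M$. By the indecomposability theorem, $F$ has a non-zero connected definable additive subgroup. One of maximal rank is a left ideal, so $F$ is definable, and is an algebraically closed field.

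Thus $D$ acts linearly on $M$. The Zariski closure of its image has a simple adjoint quotient to which $B$ maps non-trivially. By Lemma~\ref{l:dense}, $D$ maps onto this quotient, and hence so does $B$.
\end{proof}

From here until Theorem~\ref{th:sym}, \emph{no group contains an infinite elementary abelian $2$-subgroup}.

\begin{fact}\label{f:tori}
Sylow $2$-subgroups are conjugate, are finite extensions of $2$-tori, and map onto Sylow $2$-subgroups of quotients \cite{BN,ABC}. Let $H$ be connected, with a maximal $2$-torus $T$.
\begin{enumerate}
\item The \emph{Weyl group} $W_H=N_H(T)/C_H(T)$ is finite and controls fusion in $T$.
\item The centraliser in $H$ of a $2$-torus is connected \cite{AB}.
\item Every $2$-element of $H$ lies in a $2$-torus, and those of $C_H(T)$ lie in $T$. For generic $c\in H$, the group $d(c)$ is $2$-divisible and contains a maximal $2$-torus \cite{BuCh}.
\end{enumerate}
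\end{fact}

Commuting involutions $a,w\in H$ therefore lie in a common $2$-torus if and only if $w\in C^\circ_H(a)$. Finite tuples generating $2$-groups fall into countably many conjugacy classes, so a definable family of such classes is finite. By a Frattini argument, if a $2$-group $A$ normalises $H$ and $N\unlhd H$, then
\begin{equation}\label{e:lift}
C^\circ_{H/N}(A)=C_H^\circ(A)N/N\qquad\text{and}\qquad H=[H,A]\,C^\circ_H(A).
\end{equation}
A \emph{reflection} is an involution of $W_H$ whose fixed points in $T$ have Pr\"ufer corank $1$.

\begin{lem}\label{l:W}
Every $2$-element of $W_H$ is a product of reflections.
\end{lem}

\begin{proof}
We use induction on $\rk H$. Let $w\in N_H(T)$ be a $2$-element. If $T_0=C_T(w)^\circ$ is non-trivial, apply induction to $C_H(T_0)/d(T_0)$.

So let $E=C_T(w)$ be finite. We may assume that $T$ has rank at least $2$. After factoring out a finite central subgroup, we may assume that $Z(H)$ has no involutions. Choose an $E$-invariant maximal $2$-torus $T'$ of $C^\circ(w)$; it contains $w$. Some involution $z\in E$ has infinite centraliser in $T'$. Otherwise all involutions of $E$ invert $T'$; then $w^2=1$, so $w$ inverts $T$ and $E$ contains a four-group, which is impossible.

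Let $P\geqslant T\gen w$ be a Sylow $2$-subgroup of $C^\circ(z)\gen w$. Conjugating $C_{T'}(z)^\circ\gen w$ into $P$, we find $w'\in P\cap wC^\circ(z)$ with infinite centraliser in $T$. The first case applies to $w'$, and induction applies to $w^{-1}w'\in C^\circ(z)<H$.
\end{proof}

\begin{fact}\label{f:refl}
An irreducible finite reflection group over $\QQ$ of rank at least $9$ is a Weyl group of type $A$, $B$ or $D$ \cite{CE}. Its outer automorphism group is a $2$-group, and its irreducible reflection subgroups again have type $A$, $B$ or $D$. The pointwise stabiliser of a subspace is generated by reflections \cite{St}.
\end{fact}

\subsection*{Proofs: pairs of involutions}

For any element $c$ we can write $d(c)=\Delta\times\gen x$, where $\Delta$ is $2$-divisible, $x$ is a $2$-element and $c\in x\Delta$. The $2$-elements of $d(c)$ lie in $Z(C(c))$, so they are algebraic over $c$. Call $c$ \emph{divisible} if $x=1$, that is, if $d(c^2)=d(c)$. If $c$ is divisible and commutes with a $2$-element $u$, then $u\in d(uc)$.

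For an involution $a$ normalising a connected group $H$, we call $(H,a)$ \emph{divisible} if $aa^g$ is divisible for generic $g\in H$. This property passes to quotients.

\begin{lem}\label{l:hull}
Let $H$ be connected and normalised by an involution $a$. Let $g\in H$ be generic, and put $y=aa^g$.
\begin{enumerate}
\item If $c\in H$, the Sylow $2$-subgroup $D$ of $d(c)$ lies in a $2$-torus of $H$, and $d(c)\leqslant C^\circ_H(D)$.
\item If $d(y)$ has no involution, then $C_H(a)$ is connected.
\item If $(H/Z,a)$ is divisible for a central $a$-invariant subgroup $Z$, then so is $(H,a)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The group $D$ is cyclic modulo $D^\circ$, so the first claim follows from Fact~\ref{f:tori} in $C_H(D^\circ)$. An element of odd order in $W_H$ has connected fixed points on $T$. Hence $C_H(D)/C^\circ_H(D)$ is a $2$-group, and the second claim follows.

(2) This is the argument of \cite{BBC}. Let $y^{1/2}$ be the unique square root of $y$ in $d(y)$. The map $\zeta(g)=gy^{-1/2}$ takes values in $C_H(a)$, and $\zeta(cg)=c\zeta(g)$ for $c\in C_H(a)$. The coset of $\zeta(g)$ modulo $C^\circ_H(a)$ depends only on the generic type.

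(3) Let $\Delta$ be the $2$-divisible part of $d(y)$. There is a $2$-element $x\in Z\cap d(y)$ with $y\in x\Delta$. Then $ax$ is $H$-conjugate to $a$, and so is $ax^{-1}=a^h$. The element $yx^{-1}=aa^{hg}$ has the same type as $y$, and its hull is $\Delta$.
\end{proof}

For a four-group $V=\{1,i,j,k\}$ acting on $H$, define the \emph{defect}
\begin{align*}
\delta(H,V)&=\rk H+2\rk C_H(V)-\rk C_H(i)-\rk C_H(j)-\rk C_H(k)\\
&=\rk j^H-\rk j^{C_H(k)}-\rk k^{C_H(i)}.
\end{align*}
It vanishes when $V$ is not faithful, and by \eqref{e:lift} it is additive in normal series. If $E$ is elementary abelian of order $8$, expanding the definition shows that
\begin{equation}\label{e:mob}
\delta(H,V)-\sum_{u\in E\setminus V}\delta(C^\circ_H(u),V)\quad\text{is the same for all four-groups }V<E.
\end{equation}

\begin{lem}\label{l:def}
Let $H$ be connected.
\begin{enumerate}
\item Let $V=\{1,i,j,k\}\leqslant H$, with $(C^\circ(k),i)$ divisible. Let $c\in C^\circ(k)$ and $g\in C^\circ(i)$ be independent generics. Then $k^g\in d(ij^{cg})$ and $\delta(H,V)\geqslant0$. Equality holds if and only if $j^{cg}$ is generic in $j^H$.
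\item Let $a,b$ be independent generics of two classes of involutions, and let $w\in d(ab)$ be an involution. Then $\delta(H,\gen{a,w})+\delta(H,\gen{b,w})\leqslant0$.
\item If $a,b$ are $2$-elements normalising $H$ and $b\in aH$, then the maximal $2$-tori of $C_H(a)$ and $C_H(b)$ are $H$-conjugate.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $ij^c=k\cdot ii^c$, so $k\in d(ij^c)$. Thus $k^g$ is algebraic over $j^{cg}$, which therefore has rank $\rk k^{C(i)}+\rk j^{C(k)}$.

(2) If $w$ is a square in $d(ab)$, then $aw\sim a$ and $bw\sim b$, where $\sim$ denotes conjugacy. Otherwise $aw\sim b$ and $bw\sim a$. In either case the claim is a rearrangement of
\[\rk a^H+\rk b^H\leqslant\rk w^H+\rk a^{C(w)}+\rk b^{C(w)}.\]

(3) For generic $c\in C_H^\circ(a)$ we have $a\in d(ac)$, by Fact~\ref{f:tori}. So a generic conjugate of $ac$ is generic in $aH$. The maximal $2$-torus of its hull is conjugate to a maximal $2$-torus of $C_H(a)$.
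\end{proof}

Call an involution $a\in H$ \emph{weakly closed} if no other conjugate of $a$ lies in a common $2$-torus with $a$.

\begin{lem}\label{l:wc}
Let $a$ be weakly closed in a connected group $H$. Let $C\leqslant H$ be connected and $a$-invariant, and let $b$ be generic in a $C$-class of involutions of $aC$. Then $d(ab)=\Delta\times\gen{x_0}$, with $\Delta$ $2$-divisible, $x_0^2=1$ and $x_0\in C^\circ_H(a)$. If $b\in a^C$ then $x_0=1$.
\end{lem}

\begin{proof}
The last claim follows from the first, since $b\sim ax_0$. We use induction on $\rk C$, treating the class $a^C$ first. Write $d(ab)=\Delta\times\gen x$ as above. Let $R$ be the $2$-torus of $\Delta$, and put $D=R\gen x$ and $C'=C^\circ_C(D)$. By Lemma~\ref{l:hull}(1), $b\in(ax)^{C'}$.

If $C'=C$ and $b\in a^C$, then $x=1$ by Lemma~\ref{l:hull}(3). In all other cases we already know that $(C',a)$ is divisible. Put $y=aa^g$, with $g\in C'$ generic. For $r\in R$ the element $yr^2=aa^{gr}$ is also divisible, so $d(yr^2)=d(y)$. Hence $R\leqslant d(y)$ and $D\leqslant d(xy)$.

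Choose a finite subgroup $A\leqslant D$ containing $x$ and with the same centraliser as $D$. Up to conjugacy under $C_C^\circ(a)$ it lies in the base model. So the rank of $b$ is at most
\[\rk C_C(a)-\rk C_C(a,A)+\rk(ax)^{C'}.\]
For generic $h\in C^\circ_C(a)$ the element $b'=(ax)^{gh}$ has this rank, because $A^h\leqslant d(ab')$. Thus $b'$ has the type of $b$. The Sylow $2$-subgroup of $d(xy)$ is then isomorphic to $D$, hence equal to $D$. So that of $d(y)$ is $R$.

Put $Z=d(R)\gen{x^2}$. By Lemma~\ref{l:hull}(2), the centraliser of $a$ in $C'/Z$ is connected. It contains the image of $x$, so by \eqref{e:lift} some $x_0\in xZ$ lies in $C_{C'}^\circ(a)$. This element is both inverted and centralised by $a$, and it generates $d(ab)/\Delta$.
\end{proof}

Now fix a connected group $G$ with a maximal $2$-torus $T$ and Weyl group $W$. Suppose that the reflection subgroup of $W$ has an irreducible component $W_1$ of rank $m\geqslant9$, and put $S=[T,W_1]$. Let $\cH$ be the family of connected subgroups $H\geqslant T$ of one of two kinds:
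\begin{enumerate}[(i)]
\item $H=Nd(T)$, where $N$ is connected and normal in $C_G^\circ(A)$, for a subgroup $A\leqslant S$ not centralised by $W_1$;
\item $W_H$ centralises $S$.
\end{enumerate}
Any infinite $A$ is allowed in (i). The family is closed under taking connected centralisers of subgroups of $S$. Call a quotient $H$ of a member of $\cH$ \emph{exact} if $(H,a)$ is divisible and $\delta(H,V)=0$ for all involutions $a$ and four-groups $V$ in the image of $S$.

\begin{prop}\label{p:exact}
If $H\in\cH$, then $W_H$ normalises $S$ and acts on it as the group generated by the reflections in $W_H\cap W_1$. All quotients of $H$ are exact.
\end{prop}

\begin{proof}
\step{Step 1: the Weyl group.} Let $H$ be of kind (i). The intersection of $S$ with a different $W$-conjugate is centralised by $W_1$. As $W_H$ centralises $A$, it normalises $S$. Lemma~\ref{l:W} deals with its $2$-elements.

An element $\sigma\in W_H$ of odd order acts on $S$ as an element of $W_1$, by Fact~\ref{f:refl}. So it acts as a product of reflections $s\in W_1$ centralising the torus $C_S(\sigma)\geqslant A$. Such an $s$ is represented by a $2$-element of $C_G^\circ(A)$. Also $[T,s]\leqslant[S,\sigma]\leqslant N$. So this representative centralises $TN/N$, and lies in $NT$.

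\step{Step 2: reductions.} It suffices to show that $H/Z(H)$ is exact for each $H\in\cH$. Exactness of every central quotient then follows from Lemma~\ref{l:hull}(3). For an arbitrary quotient $H/N$, we may replace $H$ by $C^\circ_H(S\cap N)$, by \eqref{e:lift}. Then $S$ has the same image in $H/d(S\cap N)$ as in $H/N$, and exactness passes to $H/N$ by Lemma~\ref{l:def}(1).

We argue by induction, assuming that the quotients of all proper subgroups $C_H^\circ(s)$, $s\in S$, are exact. In Steps 3 and 4 we replace $H,T,S$ by their images modulo $Z(H)$. Then no non-trivial element of $T$ is central. By \eqref{e:mob} and Lemma~\ref{l:def}(1), all four-groups of $S$ have the same defect $\delta\geqslant0$. Put $\delta=0$ if $S$ has no four-group.

\step{Step 3: if $\delta=0$ then $H$ is exact.} Let $a\in S$ be an involution. If $W_H$ fixes $a$, then $(H,a)$ is divisible by Lemma~\ref{l:wc}. Otherwise some reflection $s$ moves $a$. The involution $k=aa^s$ lies in a subtorus centralised by $s$, so $a$ and $a^s$ are conjugate in $C^\circ(k)$. By Lemma~\ref{l:def}(1), a generic product $aa^g$ is conjugate to a generic such product in $C^\circ(k)$. So it is divisible.

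\step{Step 4: $\delta=0$ unless $S$ has rank $2$ and $W_H$ acts on it as $\Sym(3)$.} Take independent generic conjugates $a,b$ of two non-conjugate involutions of $S$. Then $d(ab)$ contains an involution $w$. Suppose that $w\in C^\circ(a)$. Then $a,b\in C^\circ(w)$ by Lemma~\ref{l:hull}(1). So $\gen{a,w}$ and $\gen{b,w}$ are conjugate into $T$, hence into $S$, and Lemma~\ref{l:def}(2) gives $2\delta\leqslant0$. It remains to choose the classes so that $w\in C^\circ(a)$.

If $W_H$ fixes an involution of $S$, take it as $a$ and use Lemma~\ref{l:wc}. Otherwise let $W'$ be an irreducible component of the action on $S$. Put $S'=[S,W']$, and write $S'=Y\otimes\mathbb Z(2^\infty)$ for a $\ZZ$-lattice $Y$. The group $W'$ fixes no non-zero vector of $Y/2Y$. So it has type $A_{n-1}$ or $B_n$ with $n\geqslant3$, or $D_n$ with $n\geqslant4$. In type $B_n$, the subgroup $D_n$ also fixes no such vector.

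After scaling, $Y$ lies between the root lattice $Q$ and the weight lattice $P$ of $A_{n-1}$ or $D_n$. If $p\in P\setminus Y$ and $2p\in Y$, then $2p$ is fixed modulo $2Y$. Hence $Y=P$. We use the standard coordinates, and let $a$ be the involution given by $e_1$.

In type $A_{n-1}$ the stabiliser of $a$ in $W'$ fixes $e_1$. In type $B_n$ it is generated by the stabiliser of $e_1$ and the sign change in $e_1$. This sign change fixes $e_2+\dots+e_n$, which is congruent to $e_1$ modulo $2P$. So in both types the stabiliser of $a$ in $W_H$ is generated by elements centralising a subtorus containing $a$. Thus $C(a)$ is connected. We are done unless all involutions of $S$ are conjugate to $a$, and this forces $S=S'$ and type $A_2$.

In type $D_n$, take $b$ in the class of the involution given by $\frac12(e_1+\dots+e_n)$. Suppose that $w\notin C^\circ(a)$. Then $b\in aC^\circ(w)$ and $w\notin C^\circ(b)$. The group $C(a)/C^\circ(a)$ has order $2$, and is generated by the sign change in $e_1$ and $e_2$. By Lemma~\ref{l:def}(3), $C(a,w)$ contains a conjugate of the subtorus spanned by $e_3,\dots,e_n$. By the same lemma in $C^\circ(w)$, so does $C(b,w)$. After conjugation, $w$ normalises $T$ and fixes some $e_i$. But an element of $N(T)\cap C(b)$ outside $C^\circ(b)$ acts on $S'$ as minus a permutation of the coordinates. This is a contradiction.

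Steps 2--4 prove the proposition whenever $W_H$ acts on $S$ as a $2$-group.

\step{Step 5: the exceptional case.} We return to $G$. Here the kernel of $S$ on $H$ is $C_S(\sigma)$, for a $3$-cycle $\sigma\in W_1$. So $H=Nd(T)$, with $N$ normal in $H_0=C_G(C_S(\sigma))$. Let $V=S/C_S(\sigma)[2]$ denote the four-group of $S/C_S(\sigma)$. The centralisers in $H_0$ of its involutions are exact, so $\delta(H_0/N,V)\geqslant0$. Hence $\delta(H,V)\leqslant\delta_0:=\delta(H_0,V)$, and it suffices to show that $\delta_0\leqslant0$.

Choose $\Sym(4)\leqslant W_1$ permuting four coordinates and containing $\sigma$. Put $A=C_S(\Sym(4))$ and $H_1=C^\circ_G(A)/d(A)$. Each transposition has connected fixed points on $S$. It follows that $W_{H_1}$ acts on $S/A$ as $\Sym(4)$, and that $S/A$ is the $2$-torus of $PGL_4$. Its involutions are $r_1,\dots,r_4$, with product $1$, and the three products $r_ir_j$. Let $Z$ be the fixed torus of $\sigma$ in $S/A$, with involution $r_4$. Put $V_0=\gen{r_1r_2,r_1r_3}$ and $V_1=\gen{r_1,r_2}$.

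We claim that $\delta(C^\circ(r_4),V_0)=\delta_0$. Let $Z_j\leqslant Z$ have order $2^j$, for $j\geqslant1$, and put $C_j=C^\circ_{H_1}(Z_j)/Z_j$. The involutions of the image of $S$ in $C_j$ form $\gen z\times V_0$. Here $z$ is weakly closed, and the other six have exact centralisers. By \eqref{e:mob}, each four-group containing $z$ has defect $\delta(C_j,V_0)-\delta(C_{j+1},V_0)$. This is non-negative by Lemma~\ref{l:def}(1). It is non-positive by Lemmas~\ref{l:wc} and~\ref{l:def}(2), since both four-groups arising there contain a conjugate of $z$. So $\delta(C_j,V_0)$ is constant, and for large $j$ it equals $\delta_0$.

The groups $C^\circ(r_ir_j)$ are exact. Hence $\delta(H_1,V_1)\geqslant0$, and \eqref{e:mob} gives
\[\delta(H_1,V_0)=\delta(H_1,V_1)+2\delta_0.\]
Put $a=r_1$ and $b=r_1r_2$, and let $g\in H_1$ be generic. As in Step 4, $C(a)$ is connected. If an involution of $d(ab^g)$ is a square there, Lemma~\ref{l:def}(2) gives $\delta(H_1,V_1)+\delta(H_1,V_0)\leqslant0$. Then $\delta_0\leqslant0$, as required.

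Otherwise $ab^g=wy^2$, where $w$ is the only involution of $d(ab^g)$, and $y$ is the unique such element of its $2$-divisible part. Then $h=gy^{-1}$ conjugates $b$ to $aw$, so $a^{h^{-1}}\in C^\circ(b)$. The conjugates of $a$ in $C^\circ(b)$ form two classes, represented by $r_1$ and $r_3$. The class of $a^{h^{-1}}$ depends only on the generic type. But multiplying $g$ on the left by a representative of $(13)(24)$ changes this class, a contradiction.
\end{proof}

\subsection*{Proofs: weights}

Let $\hat S\cong\ZZ^m$ be the character group of $S$. For a submodule $\Lambda$ with annihilator $\Lambda^\perp\leqslant S$, put $G_\Lambda=C_G^\circ(\Lambda^\perp)$. This group lies in $\cH$ when $\Lambda$ has rank less than $m$.

For $0\ne\chi\in\hat S$, choose $r_\chi\in S$ such that $\chi(r_\chi)$ has order $2$. For a connected group $H$ on which $S$ acts, put
\[E_\chi(H)=[C_H^\circ(\ker\chi),r_\chi],\qquad\mu_\chi(H)=\rk r_\chi^{C^\circ_H(\ker\chi)}.\]
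We call $\chi$ a \emph{weight} of $H$ if $E_\chi(H)\ne1$, and we write $E_\chi=E_\chi(G)$. The weights of $G_\Lambda$ are the weights of $G$ that lie in $\Lambda$. Sums over weights are taken up to units of $\ZZ$.

\begin{lem}\label{l:wt}
Let $H$ be a quotient of a member of $\cH$.
\begin{enumerate}
\item If $R\leqslant S$, then $[H,R]$ is generated by the $E_\chi(H)$ with $\chi(R)\ne1$.
\item If $r\in S$ acts on $H$ as an involution, then $\rk r^H=\sum_{\chi(r)\ne1}\mu_\chi(H)$.
\item The weights of $G$ lie on at most $\rk G$ lines of $\hat S\otimes\QQ$.
\item $G$ is generated by $C_G(S)$ and the $E_\chi$, and \textup{(1)} holds for $G$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove (1) and (2) by induction on $\rk H$. If $r\in R$ acts as an involution, then $[H,R]=[H,r][C^\circ(r),R]$. So it suffices to treat $R=\gen r$. Both claims are clear if $S$ acts through a torus of rank $1$.

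Otherwise work modulo the centre, and take a four-group $\{1,i,r,k\}$ in the image of $S$. Its defect is zero, which gives (2). By Lemma~\ref{l:def}(1) and \eqref{e:lift}, the generic conjugates of $r$ lie in the subgroup generated by $r$, $[C^\circ(i),r]$ and $[C^\circ(k),r]$. The normal core of this subgroup is a finite intersection of its conjugates, so it contains $r^H$. This gives (1).

(3) By (2) and induction, $\rk H=\rk C_H(S)+\sum\mu_\chi(H)$. Let $V$ be the four-group of $[S,\sigma]$, for a $3$-cycle $\sigma\in W_1$. The connected centralisers of its involutions lie in $\cH$, so $\delta(G,V)\geqslant0$. This says that $\rk G\geqslant\rk C_G(S)+\sum\mu_\chi(G)$.

(4) Let $G_1$ be generated by the $G_\Lambda$ with $\Lambda$ of rank less than $m$. Suppose that $G_1<G$. Take a minimal subgroup $C^\circ_G(A)\not\leqslant G_1$ with $A\leqslant T$, and let $H$ be its quotient by its centre. The image $\bar T$ of $T$ has rank at least $m$, and $M=\gen{C_H^\circ(t):1\ne t\in\bar T}$ is proper in $H$.

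The group $M$ contains representatives of all reflections. So it has odd index in $M^*=MN_H(\bar T)$, by Lemma~\ref{l:W}. Also $M^*$ contains the centraliser of every involution of $M$. Suppose that $a,b\in\bar T$ are non-conjugate involutions. For any $g$, an involution of $d(ab^g)$ centralises $a$, so it lies in $M$. It centralises $b^g$, so $b^g\in M$. Then $H=[H,b]C^\circ(b)\leqslant M$, which is false.

Hence $W_H$ is transitive on the involutions of $\bar T$. So $\bar T$ is the image of the product $S^+$ of the $W$-conjugates of $S$. By Lemma~\ref{l:W}, $W$ preserves a non-degenerate quadratic form on the lattice of $S^+$. Therefore $W_H$ preserves a non-zero form on the lattice of $\bar T$. Scale it to be non-zero modulo $2$. By transitivity it is anisotropic modulo $2$, which is impossible in three or more variables.

Thus $G=G_1$, and the first claim follows from (1). The group generated by the $E_\chi$ with $\chi(R)\ne1$ is normalised by $C_G(S)$. It is also normalised by each $E_\psi$, by (1) applied to the groups $G_{\ZZ\chi+\ZZ\psi}$. So it is normal, and equals $[G,R]$.
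\end{proof}

\subsection*{Proofs: a generic projective geometry}

For the next proposition, the model is the group $GL(V_0\oplus\dots\oplus V_5)$. There $r_i$ negates $V_i$, and $\tau$ negates $V_5$. We shall recover the additive group $\mathrm{Hom}(V_0,V_1)$.

\begin{prop}\label{p:geo}
Let $H\leqslant H^+$ be the images of two members of $\cH$ in a quotient of the larger one. Let $r_1,\dots,r_4,\tau$ generate an elementary abelian group of order $32$ in the image of $S$, and put $r_0=\tau r_1r_2r_3r_4$. Let $D\leqslant H$ be connected, and let $B\unlhd D$ be single-headed. Suppose that:
\begin{enumerate}[(a)]
\item each weight of $H^+$ is non-trivial on at most two of $r_0,\dots,r_4,\tau$;
\item $H$ centralises $\tau$, the group $[H^+,\tau]$ has trivial centraliser in $H^+$, and $[H,r_i]$ is the same for $0\leqslant i\leqslant4$;
\item $D$ centralises $r_1,\dots,r_4$, and centralises $E_\chi(H)$ whenever $\chi$ is non-trivial on two of them;
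\item $B$ does not centralise $[C_H^\circ(r_2r_3r_4),r_0]$, and a $2$-torus of $D$ acts non-trivially on $\hd(B)$.
\end{enumerate}
Then $\hd(B)$ is algebraic.
\end{prop}

\begin{proof}
Centralisers and conjugates are taken in $H$ unless we say otherwise. For $I\subseteq\{0,\dots,4\}$ put $r_I=\prod_{i\in I}r_i$, and say that its conjugates have \emph{type} $I$. Let $\mu_{ij}$ be the sum of the $\mu_\chi(H)$ with $\chi$ non-trivial on $r_i$ and $r_j$. Let $I\subseteq K$. By (a) and Lemma~\ref{l:wt},
\begin{equation}\label{e:rk}
\rk r_I^{C^\circ(r_K)}=\sum_{i\in I,\ j\in K\setminus I}\mu_{ij}.
\end{equation}
For the same reason, $[C_{H^+}^\circ(r_K),r_I]$ centralises $\tau$ and each $r_l$ with $l\notin K$.

\step{Step 1: joins.} Let $a,b$ have disjoint types $I,J$. Put $K=I\cup J$ and $C=C^\circ(r_K)$. A \emph{join} of $a$ and $b$ is an involution $w\in d(ab)$ such that $(a,b,w)$ is conjugate to a member of $r_I^C\times r_J^C\times\{r_K\}$. Independent generics have a join, by exactness and Lemma~\ref{l:def}(1). We show that a join is unique, and then denote it by $a\vee b$.

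Let $w=r_K$ and $w'=wu$ be joins. We have $d(ab)\leqslant\gen w[C^\circ_{H^+}(w),r_I]$. This group is normal in $C^\circ_{H^+}(w)$ and centralises $\tau$. So $u$ centralises the class of $\tau$ under $C^\circ_{H^+}(w)$.

By Lemma~\ref{l:hull}(1), $E=\gen{w,u,\tau}$ is conjugate into the image of $S$. For $X\subseteq E$ let $\rho(X)$ be the rank of the class of $\tau$ under $C_{H^+}(X)$. Exactness gives
\[\rho(X)=\rho(X,e)+\rho(X,e\tau)\qquad(e\in E).\]
Since $w$ and $w'$ are conjugate in $H$, we have $\rho(w')=\rho(w)=\rho(w,u)=\rho(w',u)$. Hence $\rho(w,u\tau)=\rho(w',u\tau)=0$. As $\gen{w',u\tau}=\gen{w\tau,u\tau}$, it follows that $\rho(u\tau)=0$, and so $\rho(u)=\rho(\emptyset)$. Thus $u$ centralises the generic conjugates of $\tau$ in $H^+$. Then it centralises $[H^+,\tau]$, and $u=1$.

\step{Step 2: incidence.} Let $a_1,\dots,a_p$ be independent generics of disjoint types $I_1,\dots,I_p$, with union $K$. We claim that every ordering and bracketing gives the same join $w$. Moreover, $(a_1,\dots,a_p,w)$ is a generic conjugate of a generic point of
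\begin{equation}\label{e:std}
r_{I_1}^{C^\circ(r_K)}\times\dots\times r_{I_p}^{C^\circ(r_K)}\times\{r_K\}.
\end{equation}

Consider a bracketing into two parts, with types $K_1$ and $K_2$. Conjugate the standard forms of the two parts, given by induction, by $e_1h$ and $e_2h$. Here $e_1,e_2\in C^\circ(r_K)$ and $h\in H$ are independent generics. The two partial joins are independent by Lemma~\ref{l:def}(1), so the resulting tuple is generic. Its join is $r_K^h$. It lies in the $h$-conjugate of \eqref{e:std}, because $[C^\circ(r_{K_l}),r_{I_j}]$ centralises $r_K$ when $I_j\subseteq K_l$. By \eqref{e:rk} it has the maximal possible rank in the union of the conjugates of \eqref{e:std}. So every bracketing gives the generic type of this union, and the claim follows.

For three independent generics $a,b,c$ of disjoint types $I,J,J'$, with join $w$, we also have
\begin{equation}\label{e:meet}
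a\in\dcl(a\vee b,\ a\vee c,\ w).
\end{equation}
To see this, conjugate so that $w=r_K$ and $a=r_I$. Lemma~\ref{l:def}(1), applied in $C^\circ(w)$, gives $w(a\vee b)=r_{J'}^g$ and $w(a\vee c)=r_J^{g'}$. Here $g,g'$ are independent generics of $C^\circ(w,a)$. By divisibility, the join of these two involutions is $wa$.

All these statements are invariant under conjugation. So they apply to any tuple which has an independent generic conjugate.

\step{Step 3: perspectivities.} Put $z=r_1r_2r_3r_4$, and let $\mathcal C_i$ be the class of $r_i$ under $C^\circ(z)$. A \emph{frame} is an independent generic tuple $(v,u_2,u_3,u_4)$ in $\mathcal C_1\times\dots\times\mathcal C_4$. By (c) and Lemma~\ref{l:wt}(1), $D$ centralises $[C^\circ(z),r_i]$ for $1\leqslant i\leqslant 4$, and hence all frames.

Fix a frame, and a small model $\cM$ containing it. Put $u=u_2\vee u_3\vee u_4$. For $i\in\{2,3,4\}$ let $n_i$ be the join of the two $u_j$ with $j\ne i$, and put $a_i=v\vee n_i$. Call $b$ an \emph{$i$-companion} if it realises the non-forking extension of $\stp(u/n_i)$ to $\cM$.

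If $e\in\mathcal C_i$ is generic over $\cM$, then $e\vee n_i$ is an $i$-companion. So is $u_i'\vee n_i$, if $u_i'$ realises the non-forking extension of $\stp(u_i/v\vee u_i)$ to $\cM$. Indeed, replacing $u_i$ by $u_i'$ gives a frame. By \eqref{e:meet}, $u_i'\vee n_i$ has rank $\mu_{1i}=\rk(u/n_i)$ over $\cM$. Thus every $i$-companion has both forms.

Let $x$ of type $\{0\}$ be generic over $\cM$ and $b=u_i'\vee n_i$. Put
\[\xi=x\vee u,\qquad\xi'=x\vee b,\qquad y=x\vee a_i.\]
By \eqref{e:meet}, $x\vee n_i$ is interdefinable with $(\xi,y)$, and also with $(\xi',y)$. By \eqref{e:rk} its rank is $\mu_{01}+\mu_{0i}$, while $\xi$ and $\xi'$ have rank $\mu_{01}$, and $y$ has rank $\mu_{0i}$. So $y$ is independent from each of $\xi$ and $\xi'$. It therefore determines the germ $f_y=f_y^b$ of a definable bijection $\xi\mapsto\xi'$.

Let $p=\mathrm{tp}(\xi/\cM)$. An \emph{$i$-holonomy} is a germ $f_{y'}^{-1}f_y$ on $p$, where $y$ and $y'$ both have the type of $x\vee a_i$ over $\cM b$.

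Take $u_2',u_3'$ independent over $\cM$. Replacing $u_2$, or $u_3$, or both, gives a frame. The element $y_2=x\vee a_2$ is unchanged when $u_3$ is replaced, since $v\vee u_3'=v\vee u_3$. The same holds for $y_3=x\vee a_3$ and $u_2$. By \eqref{e:meet} and \eqref{e:rk}, the elements $\xi,y_2,y_3$ are independent. Computing $x\vee u_2'\vee u_3'\vee u_4$ in two ways gives
\[f'_{y_3}f_{y_2}=f'_{y_2}f_{y_3},\]
where a prime refers to the frame in which the other member has been replaced. Hence:
\begin{equation}\label{e:conj}
f_{y_2}\text{ conjugates }f_{y_3'}^{-1}f_{y_3}\text{ to }(f'_{y_3'})^{-1}f'_{y_3},\text{ whatever the independent }y_2.
\end{equation}
In particular, by symmetry, $i$-holonomies and $j$-holonomies with independent parameters commute when $i\ne j$.

\step{Step 4: connectedness.} Fix $i\in\{1,\dots,4\}$. Take independent generics $g_0\in H$, $c_j\in C^\circ(r_0)$ and $c_j'\in C^\circ(r_0r_i)$. Put
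\[g_j=c'_jc_jg_{j-1},\qquad x_j=r_0^{g_j},\qquad w_j=(r_0r_i)^{c_jg_{j-1}}.\]
By Lemma~\ref{l:wt}(1), $C^\circ(r_0)$ and $C^\circ(r_0r_i)$ generate a subgroup containing $[H,r_i]=[H,r_0]$. So they generate $H$, and $x_\ell$ is independent from $x_0$ for some $\ell$.

By Lemma~\ref{l:def}(1) and the uniqueness of joins, the join of $r_0$ with a generic element of type $\{i\}$ is generic in $(r_0r_i)^{C^\circ(r_0)}$. This class is therefore invariant under $C(r_0)$. If $e\in\mathcal C_i$ is generic over $x_{j-1}$, then $e$ is definable from $x_{j-1}\vee e$, by \eqref{e:meet}. Comparing ranks, we see that $x_{j-1}\vee e$ has the type of $w_j$ over $x_{j-1}$. Consequently
\begin{equation}\label{e:walk}
x_{j-1}\vee e_j=w_j=x_j\vee e_j,
\end{equation}
for some $e_j\in\mathcal C_i$ which is generic over all earlier terms. The second equality holds because $x_j$ and $x_{j-1}$ have the same strong type over $w_j$.

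\step{Step 5: an abelian group.} Take this sequence for $i\in\{2,3,4\}$. Put $b_j=e_j\vee n_i$ and $y_j=x_j\vee a_i$. By \eqref{e:walk}, the holonomy $(f^{b_j}_{y_j})^{-1}f^{b_j}_{y_{j-1}}$ sends $x_{j-1}\vee u$ to $x_j\vee u$. By \eqref{e:meet}, $x_j$ is interdefinable with $y_j$ over $w_j$. So $y_j$ is generic over $e_j$ and the earlier terms. Hence all the $b_j$ and $y_j$ together are independent from $x_0\vee u$.

Let $q_i$ be the type over $\cM$ of the product of these $\ell$ holonomies. Then $q_i$ is \emph{transitive}: a realisation sends an independent $\xi\models p$ to a point independent from $\xi$. Independent realisations of $q_i$ and $q_j$ commute for $i\ne j$.

Suppose that two germs commute with the independent realisations of $q_j$, and agree at a point $\xi$ generic over each of them. Then they agree at $k\xi$ for an independent $k\models q_j$. This point is generic over both, so the germs are equal. It follows that $q_2=q_3=q_4$; call this type $q$.

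Let $\Gamma$ be the group of germs on $p$ that commute with the independent realisations of $q$. By the same argument, an element of $\Gamma$ realises $q$ if it sends a generic point to an independent one. So $q$ is invariant under inversion and under translation by $\Gamma$. By Hrushovski's theorem on germs (see \cite[Chapter 5]{PoSG}), $\Gamma$ is a connected definable group with generic type $q$, and $p$ is the generic type of a definable $\Gamma$-torsor. The group $\Gamma$ is abelian. For each $i$ it is generated by the $i$-holonomies.

Conjugation by $D$ fixes all frames. So $D$ acts by germs on $p$, and acts definably on $\Gamma$. Now $u=(r_2r_3r_4)^c$ for some $c\in[C^\circ(z),r_2r_3r_4]$, and $c$ centralises $D$ and $r_0$. The involution $\xi u$ is generic in the class of $r_0$ under $C^\circ(u)$. By (d), $B$ acts non-trivially on $p$. If $B$ centralised $\Gamma$, its germs would lie in $\Gamma$; but $B$ is perfect. So $\Gamma_1=[\Gamma,B]$ is non-zero, and $\Gamma_1=[\Gamma_1,B]$.

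\step{Step 6: scalars.} Let $\pi:\Gamma_1\to M$ be an irreducible quotient for $D$, and enlarge $\cM$ so that $\pi$ is defined over it. Let $b=u_2'\vee n_2$ be a $2$-companion, and let $\Gamma'$ be the group of the frame $(v,u_2',u_3,u_4)$.

Let $a$ realise the non-forking extension of $\stp(a_2/n_2)$ to $\cM b$. As in Step 3, $a=v'\vee n_2$ for some $v'$ with $v'\vee u_2=v\vee u_2$. Also $a=e\vee n_2$ for a generic $e\in\mathcal C_1$. Replacing $v$ by $v'$ does not change $u$, $n_3$ or $a_3$. So it does not change the $3$-holonomies or $\Gamma$. Likewise it does not change $\Gamma'$.

By \eqref{e:conj}, the perspectivities $f_y^b$ of the new frame all induce the same isomorphism $\lambda_a:\Gamma'\to\Gamma$. It commutes with $D$, because $D$ only permutes the parameters $y$. After choosing origins in the two torsors, we have
\[x\vee u=\lambda_a(x\vee b)+c_a(x\vee a)\]
for generic $x$, where $c_a$ is a definable function.

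Let $\Gamma_b$ be the sum of the images of all the $\lambda_a-\lambda_{a'}$. Modulo $\Gamma_b$, the element $\eta(x)=x\vee u-\lambda_a(x\vee b)$ does not depend on $a$. For each $a$ it depends only on $x\vee a$. Apply \eqref{e:walk} with $i=1$, taking $a=e_j\vee n_2$ at the $j$th step. We obtain $\eta(x_0)=\eta(x_\ell)$. So $\eta$ is generically constant, and so is $c_a$ modulo $\Gamma_b$.

Thus the $2$-holonomies given by $a$ and $b$ lie in $\Gamma_b$. Fixing $a$ and varying $b$, we find that $\Gamma=\sum_b\Gamma_b$. Therefore $\Gamma_1$ is the sum of the groups $(\lambda_a-\lambda_{a'})[\Gamma',B]$. So $\pi\lambda_a$ is not independent of $a$. As the type of $a$ is stationary, there are infinitely many such maps. The maps $\pi\lambda_a\lambda_{a'}^{-1}$, for fixed $a'$, give an infinite definable family of $D$-homomorphisms $\Gamma_1\to M$. Lemma~\ref{l:schur} now applies.
\end{proof}

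\subsection*{Proofs: the local subgroups}

Assume from now on that $G$ has an infinite simple normal subgroup $L$ with $C_G(L)=1$. All submodules $\Lambda,\Lambda'\leqslant\hat S$ below have rank less than $m$.

A \emph{witness} at $\Lambda$ is a single-headed normal subgroup $B$ of $G_\Lambda$ such that $\hd(B)$ is not algebraic and $S$ acts non-trivially on it. Suppose that $G_\Lambda$ has a non-abelian, non-algebraic chief factor on which $S$ acts non-trivially. Then the smallest normal subgroup covering that factor is a witness.

A weight $\chi\notin\QQ\Lambda$ is \emph{active} for $B$ if $E_\chi$ does not centralise $B$. The line it spans in $(\hat S/\Lambda)\otimes\QQ$ is then an \emph{active direction}. Let $\nu(B)$ be the number of active directions. The group $[G,(\Lambda^\perp)^\circ]$ contains $L$, so Lemma~\ref{l:wt}(3) and (4) give
\[1\leqslant\nu(B)\leqslant\rk G.\]

\begin{lem}\label{l:wit}
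Let $B$ be a witness at $\Lambda$, let $R\leqslant\Lambda^\perp$ be a $2$-torus, and let $\Lambda\leqslant\Lambda'$.
\begin{enumerate}
\item Let $Y=[Y,R]$ be a connected subgroup normalised by $B$ and $S$. If $[Y,B]$ is solvable, then it is trivial.
\item Suppose that $Y=[Y,R]$ is normal in $G_{\Lambda'}$ and is not centralised by $B$. Then $Y\cap\gen{B^{G_{\Lambda'}}}$ contains a minimal non-solvable normal subgroup $M$ of $G_{\Lambda'}$. Any such $M$ is a witness, and $B$ acts non-trivially on $\hd(M)$.
\item Let $\psi\notin\QQ\Lambda'$, with $\Lambda'+\ZZ\psi$ of rank less than $m$. If no $\chi$ with $\Lambda'+\ZZ\chi=\Lambda'+\ZZ\psi$ is active for $B$, then $E_\psi$ centralises $\gen{B^{G_{\Lambda'}}}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We prove this for sections, by induction on $\rk Y$. Let $Z\leqslant Y$ be a minimal connected normal subgroup of $YBd(S)$. By induction $B$ centralises $Y/Z$. Since $B$ is perfect, we are done if it also centralises $Z$. This is the case when $Z$ is non-abelian, as $[Z,B]$ is solvable.

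Let $Z$ be abelian. The torus $R$ is central in $D=Bd(S)$. If $B$ acted non-trivially on $[Z,R]$, then $d(R)$ would supply the family required in Lemma~\ref{l:schur}, and $\hd(B)$ would be algebraic. So $B$ centralises $[Z,R]$. As $B$ and $Y$ commute in their action on $Z$, it centralises all $Y$-conjugates of $[Z,R]$. These generate $Z$ unless $[Z,R]=1$. In that case $Y=[Y,R]$ centralises $Z$. For $b\in B$, the map $y\mapsto[y,b]$ is then an $R$-invariant homomorphism $Y\to Z$, and is trivial.

(2) By (1), $M$ exists. It is single-headed, and its proper normal subgroups are solvable. It lies in the normal closures of $B$ and of $R$, so both act non-trivially on $\hd(M)$.

Suppose that $\hd(M)$ is algebraic. Then $G_{\Lambda'}$ acts on it by inner automorphisms. By \eqref{e:lift}, $G_\Lambda$ maps onto the connected centraliser of a subgroup of a torus, which is reductive. The image of $B$ is a non-trivial perfect normal subgroup of it. So $\hd(B)$ is algebraic, a contradiction.

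(3) Choose $r\in\Lambda'^\perp$ with $\psi(r)$ of order $2$. By Lemma~\ref{l:wt}(1), the normal subgroup $[G_{\Lambda'+\ZZ\psi},r]$ centralises $B$, and hence its conjugates. This subgroup contains $E_\psi$.
\end{proof}

If $\chi$ is active for $B$, apply part (2) with $\Lambda'=\Lambda+\ZZ\chi$ and $Y=[G_{\Lambda'},r]$. Here $r\in R=(\Lambda^\perp)^\circ$ is chosen with $\chi(r)$ of order $2$. We call a resulting witness a \emph{successor} of $B$ along $\chi$. The element $r$ acts non-trivially on its head.

\begin{prop}\label{p:loc}
If $m\geqslant13\log_2\rk G+18$, there is no witness at a submodule of rank at most $3$.
\end{prop}

\begin{proof}
\step{Step 1: halving.} Start with a witness $M_0$ at $\Lambda_0$. We try to construct successive successors $M_1,\dots,M_{14}$, at submodules $\Lambda_j=\Lambda_{j-1}\oplus\ZZ\chi_j$.

Given $M_j$, Lemma~\ref{l:wit}(3) shows that each of its active directions is the projection of an active direction of $M_0$. If one of them has a unique such preimage, choose a weight $\psi$ on it which is active for $M_j$. By Lemma~\ref{l:wit}(3), $\Lambda_j+\ZZ\psi=\Lambda_j+\ZZ\chi_{j+1}$ for some $\chi_{j+1}$ active for $M_0$. Let $M_{j+1}$ be a successor along $\psi$.

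If no direction has a unique preimage, then $\nu(M_j)\leqslant\nu(M_0)/2$, and we start again from $M_j$. This happens at most $\log_2\rk G$ times, and each time the rank grows by at most $13$. Since $3+13\log_2\rk G+14<m$, the construction eventually succeeds. Then every weight in $\Lambda_{14}$ which is active for $M_0$ lies in some $\Lambda_0+\ZZ\chi_i$.

For $I\subseteq\{1,\dots,14\}$, let $H_I$ be the group $G_\Lambda$ with $\Lambda=\Lambda_0+\sum_{i\in I}\ZZ\chi_i$. Let $S_i$ be the largest subtorus killed by $\Lambda_0$ and by all $\chi_l$ with $l\ne i$. Choose $r_i\in S_i$ with $\chi_i(r_i)$ of order $2$. For $\psi\in\Lambda_{14}$ put $\supp\psi=\{i:\psi(S_i)\ne1\}$. By Lemma~\ref{l:wit}(3),
\begin{equation}\label{e:two}
E_\psi\text{ centralises }\gen{M_0^{H_I}}\quad\text{whenever }|\supp\psi\setminus I|\geqslant2.
\end{equation}
The image of $M_j$ in the automorphism group of $\hd(M_{j+1})$ has $\hd(M_j)$ as a quotient. So $r_1,\dots,r_j$ all act non-trivially on $\hd(M_j)$.

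\step{Step 2: successors contain their predecessors.} Let $M=M_k$ with $2\leqslant k<14$, and let $M'$ be a successor of $M$ along $\chi_j$, for some $j>k$. We claim that $M\leqslant M'$.

The group $M=[M,S_1]$ is not centralised by $M_0$. By Lemma~\ref{l:wt}(1) and \eqref{e:two}, neither is $[(M\cap H_{\{1\}})^\circ,S_1]$. Lemma~\ref{l:wit}(2) therefore gives a witness $K\leqslant M\cap\gen{M_0^{H_{\{1\}}}}$ at $\Lambda_1$.

Suppose that $M\not\leqslant M'$. Then $M\cap M'$ is solvable. Put $Y=[C^\circ_{M'}(S_j),S_2]$. We have $[Y,K]\leqslant M\cap M'$, so $K$ centralises $Y$ by Lemma~\ref{l:wit}(1). Now $M'=[M',S_2]$ is generated by the groups $E_\psi(M')$ with $2\in\supp\psi$. Those with $j\notin\supp\psi$ lie in $Y$. The others centralise $K$, by \eqref{e:two} with $I=\{1\}$. So $K$ centralises $M'$. But $K$ is non-solvable, and the kernel of $M$ on $\hd(M')$ is solvable. This proves the claim. In particular, $M_2\leqslant M_3\leqslant\dots\leqslant M_{14}$.

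\step{Step 3: six directions.} If the Weyl group of $M_8d(T)$ centralises $S$, put $k=2$. Otherwise put $k=8$. Let $I_0=\{1,\dots,k\}$, and consider the six indices $i=k+1,\dots,k+6$.

We have $M_{14}=[M_{14},r_i]$, and $M_k$ does not centralise this group. So some weight which is non-trivial on $r_i$ is active for $M_k$. By \eqref{e:two}, it lies in $\Lambda_k+\ZZ\chi_i$. Thus $M_k$ has a successor $N_i$ along $\chi_i$. By Step 2, $N_i$ contains $M_k$, and so it is generated by its own conjugates of $M_k$.

For a non-empty set $I$ of these indices, put $P_I=\gen{N_i:i\in I}$. We claim that $P_Id(T)\in\cH$. If $k=2$, then $P_I\leqslant M_8$, so this group is of kind (ii).

If $k=8$, then $M_8$ contains a representative of a reflection $s\in W_1$, by Proposition~\ref{p:exact}. Hence it contains $R=[T,s]\leqslant S$. A Frattini argument shows that $s$ centralises the part of $T$ lying in the connected solvable radical of $M_8$. So $R$ acts non-trivially on $\hd(M_8)$, and $M_8=[M_8,R]$. If $\psi(R)\ne1$ and $E_\psi\neq1$, then $E_\psi$ does not centralise $M_8$. By \eqref{e:two}, $\psi$ involves at most one index outside $I_0$. So Lemma~\ref{l:wt}(1) gives $P_I=[H_{I_0\cup I},R]$. This subgroup is normal in $H_{I_0\cup I}$, which proves the claim.

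\step{Step 4: conclusion.} Rename the six indices $1,\dots,6$, and put $P=P_{\{1,\dots,6\}}$. Let $H^+$ be the quotient of $Pd(T)$ by the centraliser of $P$. Let $H$, $B$ and $D$ be the images of $P_{\{1,2,3,4,6\}}d(T)$, $N_6$ and $N_6d(S_6)$ respectively, and put $\tau=r_5$. We check the hypotheses of Proposition~\ref{p:geo}.

By \eqref{e:two}, $E_\psi$ centralises $N_i$ as soon as $\psi$ involves two of the six indices other than $i$. So each weight of $H^+$ involves at most two of them. This gives (a) and (c).

For $i\in I$, the normal subgroup $[P_I,r_i]$ contains $N_i$, hence $M_k$, hence all of $P_I$. Also $r_0$ acts on $N_1$ as $r_1$ does, and $P$ is perfect. This gives (b).

Finally, $[C_H^\circ(r_2r_3r_4),r_0]$ contains the image of $N_1$. Both $N_1$ and $N_6$ contain the perfect group $M_k$, and $S_6$ acts non-trivially on $\hd(N_6)$. This gives (d).

Hence $\hd(N_6)$ is algebraic, although $N_6$ is a witness.
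\end{proof}

\subsection*{Proofs: the main theorems}

We need the Curtis--Tits theorem in the following form.

\begin{fact}[\cite{Ti}; see also \cite{BB04}]\label{f:CT}
Let $X$ be generated by subgroups $X_\alpha\cong(P)SL_2(F)$, with $F$ algebraically closed, indexed by the nodes of a connected Dynkin diagram of rank at least $3$. Suppose that each $\gen{X_\alpha,X_\beta}$ is a semisimple algebraic group of the type given by the two nodes, with $X_\alpha$ and $X_\beta$ as its fundamental root $SL_2$-subgroups. Then $X/Z(X)$ is the Chevalley group over $F$ with that diagram.
\end{fact}

\begin{prop}\label{p:id}
If $m\geqslant13\log_2\rk G+18$, then $G=L$ is algebraic.
\end{prop}

\begin{proof}
Consider direct summands $\Lambda$ of $\hat S$ of rank $1$, $2$ or $3$. We call those of rank $1$ lines, and those of rank $2$ planes. Let $R_\Lambda$ be the connected solvable radical of $G_\Lambda$, and put $Q_\Lambda=[R_\Lambda,S]$. Let $U_\Lambda$ be the normal closure of $Q_\Lambda$ in $G_\Lambda$; it is nilpotent.

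By Proposition~\ref{p:loc}, $G_\Lambda/R_\Lambda$ is the central product of some quasisimple algebraic groups and a subgroup centralised by $S$. Centralisers of tori in the former are reductive. So $Q_{\Lambda'}\leqslant Q_\Lambda$ whenever $\Lambda'\leqslant\Lambda$.

We first show that all $Q_\Lambda$ are trivial. Let $Z$ be generated by the groups $C^\circ_{U_\Pi}(S)$, for all planes $\Pi$. Given a line $\alpha$, each such group lies in $U_\Lambda\cap G_\alpha$ for some $\Lambda\geqslant\Pi+\alpha$. Hence $Z$ lies in the Fitting subgroup of $G_\alpha$, and $\theta(\alpha)=Q_\alpha Z$ is nilpotent. The group $[G_\alpha,S]$ centralises $R_\alpha/U_\alpha$. So $\theta(\alpha)=U_\alpha Z$ is normal in $G_\alpha$.

Let $\Theta$ be the set of connected solvable $S$-invariant subgroups $Q$ such that $C_Q^\circ(\alpha^\perp)\leqslant\theta(\alpha)$ for every line $\alpha$. It contains $Q_\Pi Z$ for every plane $\Pi$. Let $Q\in\Theta$. By Zilber's field theorem, each infinite chief factor of $Qd(S)$ within $Q$ is centralised by some $\alpha^\perp$. So it is covered by the nilpotent group $C^\circ_Q(\alpha^\perp)$. It is therefore centralised by $C^\circ_Q(S)$, as well as by $[Q,S]$. Thus $Q$ is nilpotent, and is generated by the groups $C_Q^\circ(\alpha^\perp)$.

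Suppose that $Q\ne Q'$ are maximal in $\Theta$, chosen with $I=(Q\cap Q')^\circ$ of maximal rank. By the normaliser condition, there are lines $\alpha,\beta$ such that $N^\circ_Q(I)\cap\theta(\alpha)$ and $N^\circ_{Q'}(I)\cap\theta(\beta)$ are both infinite modulo $I$. Take a plane $\Pi\geqslant\alpha+\beta$. Then $I\cdot N^\circ_{Q_\Pi Z}(I)$ lies in $\Theta$. By the choice of $I$, a maximal member containing it equals both $Q$ and $Q'$, which is absurd.

So $\Theta$ has a largest member $Q^*$. For each line $\beta$, the group $Q^*$ is generated by $\theta(\beta)$ and the groups $[R_\Pi,\beta^\perp]$ with $\Pi\geqslant\beta$. All of these are normalised by $G_\beta$. By Lemma~\ref{l:wt}(4), $Q^*$ is normal in $G$. Being nilpotent, it is trivial.

Consequently, for each line or plane $\Lambda$, the group $X_\Lambda=[G_\Lambda,S]$ is a central product of quasisimple algebraic groups. Each root of one of these factors gives a reflection of $T$. Some such reflection moves $S$, so all reflections from that factor lie in $W_1$. Conversely, a reflection of $W_1$ centralising $\Lambda^\perp$ is represented in $G_\Lambda=X_\Lambda C_G(S)$. So the Weyl group of $X_\Lambda$ is the pointwise stabiliser of $\Lambda^\perp$ in $W_1$.

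Thus $X_\alpha$ is trivial unless $\alpha$ is a root line of $W_1$, and in that case it is a group $(P)SL_2$. The $X_\alpha$ for the simple roots satisfy the hypothesis of Fact~\ref{f:CT}. They generate a group $X$ which covers $W_1$, and so contains every $X_\alpha$. By Lemma~\ref{l:wt}(4), $X=[G,S]$. So $X\geqslant L$ and $Z(X)=1$. Hence $X=L$ is algebraic, and $G$ acts on it by inner automorphisms.
\end{proof}

We now drop all the standing assumptions.

\begin{thm}\label{th:sym}
Let $G$ be a connected group of finite Morley rank with an infinite simple definable normal subgroup $L$ such that $C_G(L)=1$. Suppose that $\Sym(t)$ is a definable section of $G$, where $t\geqslant104\log_2\rk G+144$. Then $G=L$, and $G$ is a Chevalley group over an algebraically closed field.
\end{thm}

\begin{proof}
Suppose first that $G$ has an infinite elementary abelian $2$-subgroup. Then the subgroup generated by the unipotent $2$-subgroups of $G$ contains $L$. By the main theorem of \cite{ABC} and the structure theory in its Chapter II, all infinite simple sections of that subgroup are algebraic. So $L$ is algebraic, and $G=L$.

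Otherwise let $m$ be the largest rank of an irreducible component of the reflection subgroup of $W_G$. A Sylow $2$-subgroup of $\Sym(t)$ has derived length $\lfloor\log_2t\rfloor$, and is a section of a Sylow $2$-subgroup of $G$. A finite $2$-group with a faithful representation of degree at most $m$ in characteristic $0$ is monomial. So its derived length is at most $1+\lfloor\log_2m\rfloor$. By Lemma~\ref{l:W},
\[\lfloor\log_2t\rfloor\leqslant2+\lfloor\log_2m\rfloor.\]
Hence $m>t/8\geqslant13\log_2\rk G+18$, and Proposition~\ref{p:id} applies.
\end{proof}

\begin{fact}\label{f:prim}
Let $G$ be a connected definably primitive group of finite Morley rank on a set of rank $n\geqslant1$. Let $t$ be maximal such that the action is generically $t$-transitive.
\begin{enumerate}
\item $\rk G\leqslant nt+\binom n2$ \cite[Proposition 2.3]{BC08}.
\item Either $G$ has affine type, or it has a simple definable normal subgroup with trivial centraliser, or it has two commuting regular simple definable normal subgroups \cite{MP}.
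\item If $G$ has affine type, then $t\leqslant n+1$ \cite[Theorem 2]{BB4}.
\end{enumerate}
\end{fact}

\begin{thm}\label{th:prim}
Let $G$ be a connected group of finite Morley rank acting faithfully, definably primitively and generically $t$-transitively on a set $X$ of rank $n\geqslant1$, where $t\geqslant3000+500\log_2n$. Then either $(G,X)$ has affine type, or it is isomorphic to $PGL_N(F)$ acting on a Grassmannian of $F^N$, with $F$ algebraically closed.
\end{thm}

\begin{proof}
Take $t$ maximal, and assume that the type is not affine. Then $\rk G\leqslant t(n+1)^2$. We have $t/2\geqslant208\log_2(n+1)$ and $t/2\geqslant104\log_2t+145$. Therefore
\[t-1\geqslant104\log_2\rk G+144.\]
The generic orbit on $X^t$ is invariant under permutations of the coordinates. So a point stabiliser $G_x$ has $\Sym(t-1)$ as a definable section.

Suppose that $G$ has two commuting regular simple normal subgroups. Then $G_x$ is connected, and its intersection with their product is a simple normal subgroup of rank $n$ with trivial centraliser in $G_x$. Theorem~\ref{th:sym} gives $\rk G_x=n$, which is too small. So Fact~\ref{f:prim}(2) and Theorem~\ref{th:sym} show that $G$ is a simple algebraic group.

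The group $G_x^\circ$ is generically $2$-transitive, so it contains an involution. By Lemma~\ref{l:dense}, $G_x$ is not Zariski dense. Being maximal, it is closed. By \cite[Lemma 2.8]{KR}, it is a maximal parabolic subgroup.

For the exceptional types, the values in the proof of \cite[Proposition 2.3]{KR} give $\dim G<6\dim X$, which is impossible. In types $B$, $C$ and $D$, the set $X$ is a family of totally singular subspaces. (In characteristic $2$ we regard type $B$ as type $C$.) For maximal subspaces in type $D_l$ with $l$ odd, we again have $\dim G<6\dim X$.

In the remaining cases, the form pairs two generic members of $X$ perfectly. Write $[U,U']$ for the determinant of this pairing in chosen bases. Then
\[\frac{[U_1,U_2]\,[U_3,U_4]}{[U_1,U_4]\,[U_3,U_2]}\]
is a $G$-invariant rational function on $X^4$. It equals $0$ when $U_1=U_2$, and $1$ when $U_2=U_4$. So the action is not generically $4$-transitive. Only type $A$ remains.
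\end{proof}

We close by returning to Conjecture~\ref{conj:BC}.

\begin{cor}
Conjecture~\ref{conj:BC} holds for all $n\geqslant10^4$.
\end{cor}

\begin{proof}
Let $M$ be a maximal proper definable subgroup containing $G_x$, and let $K$ be the kernel of the action on $G/M$. This action is generically $(n+2)$-transitive, on a set of rank $e\leqslant n$. It does not have affine type, by Fact~\ref{f:prim}(3). Since $n+2\geqslant3000+500\log_2n$, Theorem~\ref{th:prim} identifies it with the action of $PGL_N(F)$ on $k$-spaces.

We have $(n+2)k(N-k)\leqslant N^2-1$ and $n\geqslant e\geqslant k(N-k)\geqslant N-1$. So $e=n=N-1$, and $G/M$ is projective space. We finish as in \cite{KR}. The index of $G_x$ in $M$ is finite, so $K$ is finite and central. Then $G$ is quasisimple, hence algebraic, and its parabolic subgroup $M$ is connected. Thus $G_x=M$ and $K=1$.
\end{proof}

\end{document}
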